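\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\epsilon}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[Singularities of area-minimizing surfaces]{Tangent cones and singularities of area-minimizing surfaces in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the singularities of perimeter-minimizing sets in the three-dimensional Heisenberg group, without assuming any regularity. At every boundary point, the blow-ups converge to a unique cone, which is either a vertical plane or one of the cones of Nicolussi Golo and Ritor\'e. Near a point of the second kind, the boundary is the graph of a Lipschitz function over the $xy$--plane. It is ruled by horizontal lifts of the shortest paths to a compact planar set, and its singular set is the lift of the medial axis of that set. Conversely, every medial axis occurs locally in this way.
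\end{abstract}
\maketitle

\section{Introduction}

Every blow-up of an area-minimizing surface in $\R^3$ is a plane. In the three-dimensional Heisenberg group $\HH$, area-minimizing surfaces can have creases, and the creases can branch \cite{Pau06,CHY07,Rit09}. The following family of examples is due to Nicolussi Golo and Ritor\'e \cite{NGR20}. Let $K$ be a closed subset of the circle $S^1$ of unit horizontal vectors, with at least two points. Let $\Sigma_K$ be the union of:
\begin{itemize}
\item the horizontal rays from the origin with directions in $K$,
\item for each component $(a,b)$ of $S^1\setminus K$, the horizontal ray from the origin whose direction is the midpoint of $(a,b)$, and
\item the horizontal rays with directions $a$ and $b$ that start on this ray.
\end{itemize}
Then $\Sigma_K$ is an area-minimizing cone and a graph over the $xy$--plane. We write $C_K$ for the region above it.

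Young \cite{You20} pointed out that when $K$ is a Cantor set of positive measure, the creases of $\Sigma_K$ accumulate on a set of positive area. Thus flatness does not imply smoothness, as it does in De Giorgi's theory. He introduced contact harmonic graphs as a tool for studying the singular points of minimal surfaces in $\HH$.

So far, results on these singularities have started from a surface that already has some regularity. The characteristic sets of $C^2$ and $C^1$ minimal graphs are described in \cite{CHMY05,CHMY12}, minimal cones of class $C^1$ are classified in \cite{NGR20}, and various classes of surfaces are shown to be ruled in \cite{CCM09,GR15,MVia25}. For an arbitrary minimizer, one has density estimates, a vertical tangent plane at almost every point \cite{FSSC01}, and Monti's Lipschitz approximation \cite{Mon14}. No general monotonicity formula is available, so it has not been clear that a blow-up at a singular point must be a cone.

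In this paper, we show that the surfaces $\Sigma_K$ model all singularities of all minimizers, and we describe a minimizer exactly near each singular point.

To state the results, write $\HH=\R^3$ with the product
$$(x,y,z)\cdot(x',y',z')=\Big(x+x',y+y',z+z'+\frac{xy'-yx'}{2}\Big).$$
Let $\delta_r(x,y,z)=(rx,ry,r^2z)$ and $\pi(x,y,z)=(x,y)$. We identify $\R^2$ with the horizontal vectors and with the $xy$--plane, and put $(v_1,v_2)^\perp=(-v_2,v_1)$. Let $E$ minimize perimeter in an open set $\Omega$, with perimeter measure $\mu_E$ and inner horizontal normal $\nu_E$. We normalize $E$ so that $\partial E=\supp\mu_E$ in $\Omega$. The \emph{characteristic direction} $e_E$ is defined by $e_E^\perp=\nu_E$. Let
$$\tilde\mu_E=(\mathrm{id},e_E)_*\mu_E,\qquad \Lambda_E=\supp\tilde\mu_E\subset\Omega\times S^1,\qquad K(p)=\{k:(p,k)\in\Lambda_E\}.$$
For $p\in\partial E\cap\Omega$, the set $K(p)$ of essential limits of $e_E$ at $p$ is nonempty and compact. We call $p$ \emph{flat} if $K(p)$ is a single point and \emph{singular} otherwise. Replacing $E$ by its complement replaces $K(p)$ by $-K(p)$.

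\begin{thm}[Uniqueness of tangent cones]\label{thm:cone}
Let $E$ minimize perimeter in $\Omega$ and let $p\in\partial E\cap\Omega$. As $r\to0$, the sets $\delta_{1/r}(p^{-1}E)$ converge in $L^1_{\mathrm{loc}}$, and their boundaries converge locally in the Hausdorff sense. If $K(p)=\{k\}$, the limit is the vertical half-space with inner normal $k^\perp$. If $p$ is singular, then after possibly replacing $E$ by its complement, the limit is $C_{K(p)}$.
\end{thm}

\begin{thm}[Structure of singularities]\label{thm:structure}
Let $p$ be a singular point with tangent cone $C_{K(p)}$. Then $E$ agrees near $p$ with $\{z>u(x,y)\}$ for a Lipschitz function $u$. There is a compact set $A\subset\R^2\setminus\{\pi(p)\}$ such that for all $q\in\partial E$ near $p$,
\begin{equation}\label{eq:directions}
K(q)=\{\text{directions of the shortest segments from $\pi(q)$ to $A$}\},
\end{equation}
and the horizontal lifts of these segments starting at $q$ lie in $\partial E$.

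Conversely, let $A\subset\R^2$ be compact and nonempty. Every point outside $A$ is the center of a disc $D$ on which there is a Lipschitz function $u$ such that $\{z>u\}$ minimizes perimeter in $D\times\R$ and satisfies \eqref{eq:directions} at all points of the graph.
\end{thm}

Thus, near a singular point, the singular set is the lift of the \emph{medial axis} of $A$, the set of points with more than one nearest point in $A$.

\begin{cor}\label{cor:main}
Let $E$ minimize perimeter in $\Omega$.
\begin{enumerate}
\item The density $\lim_{r\to0}r^{-3}\mu_E(B(p,r))$ exists at every $p\in\partial E\cap\Omega$.
\item The singular set is countably $1$--rectifiable in the Carnot--Carath\'eodory metric.
\item The horizontal normal extends continuously to the set of flat points, and $\partial E$ is an intrinsic Lipschitz graph near each of them.
\end{enumerate}
\end{cor}

In place of a monotonicity formula, we prove that the sets $\Lambda_E$ converge under blow-up (Corollary~\ref{cor:kuratowski}). Every blow-up at $p$ therefore has exactly the characteristic directions in $K(p)$, and each of them occurs at the origin. This determines the blow-up, because a nonplanar entire minimizer is a graph over the $xy$--plane whose characteristic direction is the gradient of a convex function (Proposition~\ref{prop:entire}). That intermediate step also answers the area-minimizing case of the Bernstein question in \cite{You20}.

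The convergence of $\Lambda_E$ comes from harmonicity, though not from the harmonic approximation proposed in \cite{You20}. We approximate $E$ by smooth surfaces in Riemannian metrics. On these surfaces, each component of the horizontal normal is, up to a small error, a weighted harmonic function conjugate to a ratio of Jacobi fields. Its level curves cannot close up, so a value taken at even one point costs a definite amount of energy.

Several ingredients have precedents. Chen, Kao, and Lien \cite{CKL26} used penalized Riemannian approximations and second variations along contact fields in their proof of the sharp isoperimetric inequality, and our ratios of Jacobi fields play the role of their reconstructed centres. Comparing a minimizer with its own translates is a method of Savin and Valdinoci; see \cite{CSV19}. For exact minimal graphs, the conjugacy reflects the harmonicity of the Gauss map \cite{Dan11} and the duality with spacelike surfaces of constant mean curvature \cite{Lee11}. The convergence of $\Lambda_E$ is analogous to the convex hull property of such surfaces \cite{CT90}.

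Our argument gives no description of $\partial E$ near flat points beyond Corollary~\ref{cor:main}. In particular, we do not know the answer to the following question.

\begin{question}
Does the size of the neighborhood in Theorem~\ref{thm:structure} have a lower bound, in a suitable anisotropic sense, that remains useful as the diameter of $K(p)$ tends to zero?
\end{question}

\subsection{Outline of paper}
Section~\ref{sec:prelim} collects standard facts and constructs a calibration for entire minimizers. In Section~\ref{sec:riem}, we construct the Riemannian approximations and prove uniform estimates for them. Section~\ref{sec:entire} describes entire minimizers. We prove Theorem~\ref{thm:cone} in Section~\ref{sec:normals}, and Theorem~\ref{thm:structure} and Corollary~\ref{cor:main} in Section~\ref{sec:structure}.

\section{Preliminaries}\label{sec:prelim}

Constants $C$ may depend on the fixed balls, test functions, and exponents in an argument, but not on the parameters $\epsilon$ and $j$ that tend to a limit. We write $\bx=(x_1,x_2)=(x,y)$, and $D\phi$ for the gradient of a function $\phi$ on $\R^2$. Balls $B(p,r)$ and $B_r=B(0,r)$ are Kor\'anyi balls.

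\subsection{Perimeter}
Let $X=\partial_x-\frac y2\partial_z$, $Y=\partial_y+\frac x2\partial_z$, and $Z=[X,Y]=\partial_z$, and let $\nabla_\HH=(X,Y)$. For $0\le\epsilon\le1$, let $P_\epsilon(F;\cdot)$ be the total variation of $(X\one_F,Y\one_F,\epsilon Z\one_F)$. Then $\mu_F=P_0(F;\cdot)$ and $\nabla_\HH\one_F=\nu_F\mu_F$. A set $E$ of locally finite perimeter \emph{minimizes perimeter} in $\Omega$ if $\mu_E(U)\le\mu_F(U)$ whenever $U$ is open and $E\triangle F\Subset U\Subset\Omega$. We use the following facts.
\begin{enumerate}
\item[(F1)] A minimizer satisfies $\mu_E(B(p,r))\le Cr^3$ for $B(p,r)\Subset\Omega$. It has an open representative whose boundary in $\Omega$ is $\supp\mu_E$ and has Lebesgue measure zero. See \cite[Appendix A]{MV15}.
\item[(F2)] A sequence of minimizers $E_j$ has a subsequence converging in $L^1_{\mathrm{loc}}$ to a minimizer $E$. Along it, $\mu_{E_j}\to\mu_E$ weakly, and $\partial E_j\to\partial E$ locally in the Hausdorff sense \cite[Appendix A]{MV15}. By Reshetnyak's continuity theorem, $\tilde\mu_{E_j}\to\tilde\mu_E$.
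\item[(F3)] A set of locally finite, nonzero perimeter in $\HH$ with constant horizontal normal is a vertical half-space \cite[proof of Thm.\ 4.1]{FSSC01}.
\end{enumerate}

\subsection{Contact variations}
For a smooth function $\psi$, the flow of
$$V_\psi=(Y\psi)X-(X\psi)Y+\psi Z$$
preserves the horizontal distribution.

\begin{lemma}\label{lem:contact}
Let $\psi\in C_c^\infty(U)$ and let $\Phi_t$ be the flow of $V_\psi$. There are $t_\psi,C_\psi>0$ such that if $\epsilon\in[0,1]$ and $P_\epsilon(F;U)<\infty$, then $P_\epsilon(\Phi_tF;U)$ is smooth for $|t|\le t_\psi$, with second derivative at most $C_\psi P_\epsilon(F;\supp\psi)$.
\end{lemma}
\begin{proof}
Write $(X\one_F,Y\one_F,\epsilon Z\one_F)=N\mu$ with $|N|=1$. In the frame $X,Y,\epsilon Z$, the differential of $\Phi_t$ is a block matrix $\left(\begin{smallmatrix}a_t&\epsilon b_t\\0&c_t\end{smallmatrix}\right)$, where $a_t,b_t,c_t$ do not depend on $\epsilon$. If $M_t$ is its cofactor matrix, a change of variables gives $P_\epsilon(\Phi_tF;U)=\int_U|M_tN|\ud\mu$. This holds for $\epsilon=0$ too. We have $M_t=I$ when $t=0$ and outside $\supp\psi$, and the $t$--derivatives of $M_t$ are bounded uniformly in $\epsilon$.
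\end{proof}

Fix $\psi_1\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$, and let $\psi_R=\psi_1\circ\delta_{1/R}$ for $R\ge1$. Then $V_{\psi_R}=Z$ on $B_{R/2}$. By scaling, its flow satisfies
\begin{equation}\label{eq:scaled}
\frac{\mathrm d^2}{\mathrm dt^2}P_\epsilon(\Phi_tF;B_R)\le CR^{-4}P_\epsilon(F;B_{3R/4})\qquad\text{for }|t|\le t_{\psi_1}R^2.
\end{equation}

\subsection{Calibrations}
Let $d$ be a $1$--Lipschitz function on $\R^2$, with mollifications $d_\sigma$. We say that $d$ \emph{calibrates} $E$ in $U$ if
$$\lim_{\sigma\to0}\int_{U'}\big(1-e_E\cdot Dd_\sigma\circ\pi\big)\ud\mu_E=0\qquad\text{for all }U'\Subset U.$$

\begin{lemma}\label{lem:calibration}
If $E$ minimizes perimeter in $\HH$, then some $d$ calibrates $E$ in $\HH$.
\end{lemma}
\begin{proof}
By minimality and the coarea formula, $|\nabla_\HH(\one_E+\varphi)|(B_R)\ge\mu_E(B_R)$ for every $\varphi$ of bounded horizontal variation with compact support in $B_R$. By Hahn--Banach, there is a functional $\mathcal I$ of norm at most $1$ on the $\R^2$--valued measures on $B_R$ which vanishes on all such $\nabla_\HH\varphi$ and has $\mathcal I(\nabla_\HH\one_E)=\mu_E(B_R)$. On $L^1$, it is represented by a divergence-free horizontal field $\xi_R$ with $|\xi_R|\le1$. Taking $\varphi=\eta\one_F$ shows that
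$$\mathcal I(\eta\nabla_\HH\one_F)=-\int_F\xi_R\cdot\nabla_\HH\eta\qquad\text{for }\eta\in C_c^\infty(B_R).$$

Let $F=\Phi_tE$, where $\Phi_t$ is the flow of $V_{\psi_R}$. By minimality, (F1), and \eqref{eq:scaled},
$$\mu_F(B_R)-\mathcal I(\nabla_\HH\one_F)=\mu_F(B_R)-\mu_E(B_R)\le Ct^2/R.$$
This defect can only decrease when $\nabla_\HH\one_F$ is multiplied by a function with values in $[0,1]$. On $B_{R/4}$, the set $F$ is a vertical translate of $E$. So for fixed $\eta\in C^\infty_c(\HH;[0,1])$, large $R$, and $|t|\le R^{1/4}$,
$$\int\eta\ud\mu_E+\int_E\xi_R(x,y,z+t)\cdot\nabla_\HH\eta\le CR^{-1/2}.$$
Average over these $t$ and take a weak-$*$ limit as $R\to\infty$. The limit field is divergence-free and independent of $z$, so it equals $(Dd)^\perp$ for a $1$--Lipschitz $d$. Finally,
$$\int\eta\,e_E\cdot Dd_\sigma\ud\mu_E=-\int_E(Dd_\sigma)^\perp\cdot\nabla_\HH\eta\longrightarrow-\int_E(Dd)^\perp\cdot\nabla_\HH\eta\ge\int\eta\ud\mu_E.\qedhere$$
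\end{proof}

\section{Riemannian approximations}\label{sec:riem}

For $0<\epsilon\le1$, let $g_\epsilon$ be the metric with oriented orthonormal frame $X,Y,\epsilon Z$. Then $P_\epsilon$ is $\epsilon$ times the $g_\epsilon$--area. Let $h$ be a smooth function with $\lambda:=\|h\|_{C^2}\le1$. We call $F$ an \emph{$(\epsilon,h)$--minimizer} in $U$ if it minimizes $P_\epsilon(F)+\int_Fh$ with respect to compactly supported changes in $U$.

By classical regularity theory \cite{Mag12}, $\Sigma=\partial F\cap U$ is then a smooth surface. Let $N=(N_1,N_2,N_3)$ be its inner unit normal in the frame above, so that $\div_\Sigma N=h$. Let $\mu=P_\epsilon(F;\cdot)$, and put
$$e=(N_2,-N_1),\qquad\alpha=N_3/\epsilon,\qquad w=\sqrt{1+\alpha^2}.$$
Then $e$ is a horizontal vector field tangent to $\Sigma$, with $|e|^2=1-\epsilon^2\alpha^2$. We have $Z\one_F=\alpha\mu$, and Euclidean area on $\Sigma$ is locally comparable to $w\mu$. From now on, $\nabla$ and $\div$ are the operators of $(\Sigma,g_\epsilon)$, and $\star v=N\times v$. Integrals over subsets of $\Sigma$ are taken with respect to $\mu$.

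We need two more standard facts.
\begin{enumerate}
\item[(R1)] $\mu(B(p,r))\le Cr^3$ if $B(p,r)\Subset U$ and $\epsilon\le r\le1/\lambda$. This follows by comparing $F$ with $F\setminus B(p,r)$.
\item[(R2)] Fix a compact subset of $U$ and let $\epsilon$ be small. In $g_\epsilon$--balls of radius $c\epsilon$ centered at points of $\Sigma$ in this subset, $\Sigma$ is a single graph of small slope, and $|\nabla N|\le C/\epsilon$.
\end{enumerate}
Indeed, $\delta_{1/\epsilon}F$ is an almost-minimizer with uniform constants in the homogeneous manifold $(\HH,g_1)$. Entire minimizers in $\R^3$ are half-spaces, so (R2) follows from the usual compactness argument and Schauder estimates.

\subsection{Conjugate functions}
The normal component of $V_\psi$ is
$$J_\psi=\alpha\psi-e(\psi).$$
In particular, $J_1=\alpha$. Let
$$W_\psi=\alpha\nabla J_\psi-J_\psi\nabla\alpha,$$
so that $W_\psi=\alpha^2\nabla(J_\psi/\alpha)$ where $\alpha\ne0$. We abbreviate $W_i=W_{x_i}$ and $|W|^2=|W_1|^2+|W_2|^2$. If $\phi$ is in the span of $1,x,y,x^2+y^2$, then $V_\phi$ is a Killing field for $g_\epsilon$ that commutes with $Z$. For such $\phi$, let $\Psi_\phi=e^\perp\cdot D\phi$. Thus $\Psi_y=e_1$ and $\Psi_x=-e_2$.

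\begin{lemma}\label{lem:identities}
With this notation,
\begin{gather}
\div e=\alpha,\label{eq:dive}\\
\epsilon W_\phi=\star(\nabla\Psi_\phi-h\nabla\phi),\label{eq:conj}\\
\sum_ie_iW_i=\nabla\alpha+\alpha^2e,\qquad\sum_iW_i\cdot\nabla x_i=\div(\alpha e).\label{eq:sums}
\end{gather}
Consequently, on bounded sets,
\begin{equation}\label{eq:errors}
|\nabla\Psi_\phi|\le\epsilon|W_\phi|+C\lambda,\qquad|W_\phi\cdot\nabla\Psi_\phi|\le C\lambda|W_\phi|,\qquad|\div W_\phi|\le C\lambda w.
\end{equation}
\end{lemma}
\begin{proof}
For a test function $\eta$, we have $\int e(\eta)=\int_F(XY-YX)\eta=-\int\alpha\eta$. This is \eqref{eq:dive}.

Let $V,V'$ be Killing fields with normal components $J,J'$. Their covariant derivatives have the form $v\mapsto c\times v$ and $v\mapsto c'\times v$, so $[V,V']=c'\times V-c\times V'$. Let $S$ be the covariant derivative of $N$ along $\Sigma$. It is symmetric with trace $h$, so $S\star+\star S=h\star$. We compute
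\begin{gather*}
\nabla J=SV^\top+N\times c,\qquad(V\times V')^\top=\star(JV'-J'V)^\top,\\
\nabla\langle V\times V',N\rangle=S(V\times V')^\top+\langle c',N\rangle V^\top-\langle c,N\rangle V'^\top.
\end{gather*}
Combining these formulas gives
$$\nabla\langle V\times V',N\rangle+\star(J\nabla J'-J'\nabla J)=h(V\times V')^\top-N\times[V,V'].$$
For $V=Z$ and $V'=V_\phi$, we have $[V,V']=0$ and $V\times V'=\epsilon^{-1}(\phi_xX+\phi_yY)$. This gives \eqref{eq:conj}.

Next, $W_i=\alpha^2\nabla x_i-\alpha\nabla e_i+e_i\nabla\alpha$. The first part of \eqref{eq:sums} follows from $\sum e_i\nabla x_i=e$ and $|e|^2=1-\epsilon^2\alpha^2$. For the second, take the divergence of $\sum_{i\le2}N_i\star\nabla x_i=-\epsilon\alpha e$ and use \eqref{eq:conj}.

The first two bounds in \eqref{eq:errors} are immediate from \eqref{eq:conj}. For the third, $|\div W_\phi|\mu=|\mathrm dh\wedge\mathrm d\phi|$ as measures on $\Sigma$, and the right side is at most $C\lambda$ times Euclidean area.
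\end{proof}

\subsection{Estimates from stability}
\begin{lemma}\label{lem:stability}
Let $\psi$ be smooth, let $U'\Subset U$, let $1\le m<2$, and let $\epsilon$ be small. Then
\begin{equation}\label{eq:energy}
\int_{U'}\frac{|W_\psi|^2}{w^2}\le C,\qquad\int_{U'}w^m\le C.
\end{equation}
If $U=B_R$ for a sufficiently large $R$ and $\lambda\le R^{-5}$, then, with $C$ independent of $R$,
\begin{equation}\label{eq:energyR}
\int_{U'}\frac{|W_\psi|^2}{\alpha^2+R^{-1}}\le C.
\end{equation}
\end{lemma}
\begin{proof}
The second variation of $P_\epsilon(F)+\int_Fh$ is a nonnegative form $Q(f)=\int|\nabla f|^2-qf^2$, for some smooth function $q$. We may assume that $\psi\in C_c^\infty(U)$, with support independent of $R$. Since $F$ is a critical point, $Q(J_\psi)$ is the second derivative of the functional along the flow of $V_\psi$. By Lemma~\ref{lem:contact} and (R1), $Q(J_\psi)\le C$.

Let $\psi'\in C_c^\infty(U)$ equal $1$ on a neighborhood of $\overline{U'}$. For $t>0$, let $f=(J_{\psi'}^2+tJ_\psi^2)^{1/2}$. Then
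$$\int_{U'}\frac{t|W_\psi|^2}{\alpha^2+tJ_\psi^2}\le Q(J_{\psi'})+tQ(J_\psi)-Q(f)\le Q(J_{\psi'})+Ct.$$
Since $|J_\psi|\le Cw$, taking $t=1$ gives the first bound. For \eqref{eq:energyR}, take $\psi'=\psi_R$ and $t=1/R$. By \eqref{eq:scaled} and (R1), the perimeter contributes at most $C/R$ to $Q(J_{\psi_R})$. The volume term contributes at most $CR^4\lambda\le C/R$.

Finally, let $G(\alpha)=\alpha w^{m-2}$, so that $0<G'\le w^{m-2}$. By \eqref{eq:dive} and \eqref{eq:sums},
$$\div(G(\alpha)e)\ge\alpha G-\alpha^2G'-G'|W|\ge(2-m)\alpha^4w^{m-4}-w^{m-2}|W|.$$
Multiply by the square of a cutoff $\eta$ and integrate by parts. The first bound and Cauchy--Schwarz give $\int\eta^2w^m\le C+C(\int\eta^2w^{2m-2})^{1/2}$. Since $2m-2\le m$, the second bound follows.
\end{proof}

Since $w\le2/\epsilon$, taking $m=1.99$ gives
\begin{equation}\label{eq:crude}
\int_{U'}w^2\le C\epsilon^{-1/100},\qquad\int_{U'}|W_\psi|\le C\epsilon^{-1/200}.
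\end{equation}

\subsection{Construction of the approximations}
We do not know that a minimizer is determined by its boundary values, so we use the term $h$ to select it. It will be important that $h$ can be taken much smaller than $\epsilon$. Let $T_s(p,e)=(p\cdot(se),e)$ be the flow along horizontal lines in $\HH\times\R^2$, with generator $\cT$. For an $(\epsilon,h)$--minimizer, let $\tilde\mu=(\mathrm{id},e)_*\mu$.

\begin{prop}\label{prop:approx}
Let $E$ minimize perimeter in $\Omega$. Then $Z\one_E=\alpha_E\mu_E$, where $\alpha_E\in L^m_{\mathrm{loc}}(\mu_E)$ for all $m<2$, and
\begin{equation}\label{eq:transport}
\int(\cT\Phi+\alpha_E\Phi)\ud\tilde\mu_E=0\qquad\text{for all }\Phi\in C^1_c(\Omega\times\R^2).
\end{equation}
For each ball $U\Subset\Omega$, there are $(\epsilon,h_\epsilon)$--minimizers $F_\epsilon$ in $U$, with $\lambda\le\epsilon^{1.95}$, such that $F_\epsilon\to E$ in $L^1(U)$ and $\tilde\mu_{\epsilon}\to\tilde\mu_E$ as $\epsilon\to0$.
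\end{prop}
\begin{proof}
Choose a ball $U'$ with $U\Subset U'\Subset\Omega$ and $\mu_E(\partial U')=0$. Choose a smooth $h_0$ with $\|h_0\|_{C^2}\le1$ that is negative on $U'\cap E$ and positive on $U'\setminus\overline E$. By mollification and the coarea formula, there are smooth sets $G_\epsilon\to E$ with $P_\epsilon(G_\epsilon;U')\to\mu_E(U')$. Let $F_\epsilon$ minimize $P_\epsilon(F;U')+\int_{F\cap U'}h_0$ among sets that agree with $G_\epsilon$ outside $U$. Any limit $F$ agrees with $E$ outside $U$ and satisfies
$$\mu_F(U')+\int_{F\triangle E}|h_0|\le\mu_E(U').$$
So $F=E$ and $P_\epsilon(F_\epsilon;U')\to\mu_E(U')$. Since $Z\one_{F_\epsilon}=\alpha\mu_\epsilon$, the second bound in \eqref{eq:energy} shows that $Z\one_E=\alpha_E\mu_E$ in $U$, with $\alpha_E\in L^m_{\mathrm{loc}}$. As $U$ is arbitrary, this holds in $\Omega$.

It follows that $P_\epsilon(E;U')\le\mu_E(U')+C\epsilon^{1.99}$. We repeat the construction with $G_\epsilon=E$ and with $\epsilon^{1.95}h_0$ in place of $h_0$. The new minimizers satisfy
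$$P_\epsilon(F_\epsilon;U')+\epsilon^{1.95}\int_{F_\epsilon\triangle E}|h_0|\le\mu_E(U')+C\epsilon^{1.99}.$$
Since $P_\epsilon(F_\epsilon;U')\ge\mu_E(U')$, they converge to $E$, and their perimeters converge. Reshetnyak's theorem gives $\tilde\mu_\epsilon\to\tilde\mu_E$. By \eqref{eq:energy}, any weak limit of $\alpha\tilde\mu_\epsilon$ has a density with respect to $\tilde\mu_E$, and this density must be $\alpha_E$. By \eqref{eq:errors} and \eqref{eq:crude}, $\int|\nabla e|\to0$ on compact sets. Passing to the limit in $\int\div(\Phi(p,e)e)=0$ gives \eqref{eq:transport} in $U$, and hence in $\Omega$.
\end{proof}

\section{Entire minimizers}\label{sec:entire}

Suppose that $E_j$ minimizes perimeter in $B_{2R_j}$, where $R_j\to\infty$, and that $E_j\to E$ in $L^1_{\mathrm{loc}}$. We call this an \emph{expanding sequence}. Examples are blow-up sequences and, when $E$ minimizes in $\HH$, the constant sequence.

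Let $F_{j,\epsilon}$ be the approximations of $E_j$ in $B_{R_j}$ given by Proposition~\ref{prop:approx}. There are $0<\bar\epsilon_j\le R_j^{-100}$ such that for every choice of $\epsilon_j\le\bar\epsilon_j$, the sets $F_j=F_{j,\epsilon_j}$ converge to $E$ and $\tilde\mu_j\to\tilde\mu_E$. We call $F_j$ an \emph{admissible sequence} and denote its boundary by $\Sigma_j$. We usually omit the index $j$. Put
$$\kappa=R_j^{-1/2},\qquad\theta=\kappa^{1/2}.$$
By \eqref{eq:energyR} and \eqref{eq:sums}, on every fixed ball $B$,
\begin{equation}\label{eq:admissible}
\int_B\frac{|W_\psi|^2}{\alpha^2+\kappa^2}\le C,\qquad|\nabla\alpha|\le|W|+\alpha^2.
\end{equation}
Let $\chi(t)$ be $0$ for $t\le\kappa$, $1$ for $t\ge\theta$, and affine in $\log t$ in between. Let $\chi^\pm=\chi(\pm\alpha)$. Then \eqref{eq:admissible} gives
\begin{equation}\label{eq:chi}
\int_B|\nabla\chi^\pm|^2\le C|\log\kappa|^{-2}\to0.
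\end{equation}

\begin{lemma}\label{lem:rays}
Let $d$ calibrate $E$ in $U$. Let $\tilde\mu'\le\tilde\mu_E$ be a positive measure with $\int\cT\Phi\ud\tilde\mu'\le0$ for all nonnegative $\Phi\in C_c^1(U\times\R^2)$. If $(p,e)\in\supp\tilde\mu'$, $s\ge0$, and $p\cdot(te)\in U$ for $0\le t\le s$, then
$$T_s(p,e)\in\supp\tilde\mu'\qquad\text{and}\qquad d(\pi(p)+se)=d(\pi(p))+s.$$
\end{lemma}
\begin{proof}
Let $O$ be a small neighborhood of $(p,e)$. The hypothesis implies $(T_t)_*(\tilde\mu'|_O)\le\tilde\mu'$ for $0\le t\le s$, which gives the first claim. It also implies that for some $U'\Subset U$,
$$\int_O\big(s-d_\sigma(\pi(q)+sk)+d_\sigma(\pi(q))\big)\ud\tilde\mu'(q,k)\le s\int_{U'}(1-e_E\cdot Dd_\sigma)\ud\mu_E.$$
Let $\sigma\to0$. The integrand on the left becomes nonnegative and continuous with integral zero, so it vanishes at $(p,e)$.
\end{proof}

\begin{prop}\label{prop:entire}
Let $E$ be the limit of an expanding sequence. Suppose that $\partial E\ne\emptyset$ and that $E$ is not a vertical half-space. After possibly passing to complements, the following hold.
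\begin{enumerate}
\item $E=\{z>u\}$ for a locally Lipschitz function $u$ on $\R^2$.
\item $\Lambda_E$ is invariant under $T_s$ for $s\ge0$. There is a convex function $d$ on $\R^2$ such that $e$ is a subgradient of $d$ at $\pi(p)$ for all $(p,e)\in\Lambda_E$, and $d$ is the supremum of the corresponding affine functions.
\item For every admissible sequence, $\int_B\chi^-\to0$ on every ball $B$.
\end{enumerate}
\end{prop}
\begin{proof}
Along a subsequence, let $\tilde\mu^\pm=\lim\chi^\pm\tilde\mu_j$, and let $\tilde\mu^0=\tilde\mu_E-\tilde\mu^+-\tilde\mu^-$. By \eqref{eq:chi} and the proof of \eqref{eq:transport}, $\int\chi^\pm(\cT\Phi+\alpha\Phi)\to0$. Thus, for $\Phi\ge0$,
$$\int\cT\Phi\ud\tilde\mu^+\le0,\qquad\int\cT\Phi\ud\tilde\mu^-\ge0,\qquad\int\cT\Phi\ud\tilde\mu^0=0.$$
Let $d$ be as in Lemma~\ref{lem:calibration}. If $(p,e)\in\supp(\tilde\mu^++\tilde\mu^0)$, Lemma~\ref{lem:rays} shows that $d$ increases with unit speed along the ray from $\pi(p)$ in direction $e$. Since $d$ is $1$--Lipschitz, this implies
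\begin{equation}\label{eq:support}
d(\bx)\ge d(\pi(p))+e\cdot(\bx-\pi(p))\qquad\text{for all }\bx\in\R^2.
\end{equation}
Reversing the flow gives the opposite inequality for $(p,e)\in\supp(\tilde\mu^-+\tilde\mu^0)$. If both supports are nonempty, then all of these affine functions have the same gradient, and $E$ is a half-space by (F3). So, after passing to complements if necessary, $\tilde\mu_E=\tilde\mu^+$.

By \eqref{eq:transport}, $\alpha_E\ge0$. Replace $d$ by the supremum of the affine functions in \eqref{eq:support}. This proves (2), and by (F3) the new $d$ is not affine.

We have $E=\{z>u\}$ for some $u\colon\R^2\to[-\infty,\infty]$, and $\pi_*(\alpha_E\mu_E)\le\mathcal L^2$. Fix a disc $D$. There is an $S$ such that $\pi(p)+Se\notin D$ for all $(p,e)\in\Lambda_E$. Otherwise, a limit of segments would give a ray along which $d$ decreases with unit speed. Then $d$ would lie below an affine function, so it would be affine. Integrating \eqref{eq:transport} along the flow gives
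$$\tilde\mu_E=(T_S)_*\tilde\mu_E+\int_0^S(T_s)_*(\alpha_E\tilde\mu_E)\ud s,$$
and the first term on the right vanishes over $D$. For $\alpha_E\tilde\mu_E$--a.e.\ $(p,e)$, the function $d$ is differentiable at $\pi(p)$ and $e=Dd(\pi(p))$. By convexity, the map $\bx\mapsto\bx+sDd(\bx)$ does not decrease distances. Hence $\pi_*\mu_E\le S\mathcal L^2$ on $D$.

Since $\partial_x=X+\frac y2Z$ and $\partial_y=Y-\frac x2Z$, it follows that the truncations of $u$ are uniformly Lipschitz on $D$. As $\partial E\ne\emptyset$, this proves (1).

Finally, $\alpha_E$ is nonnegative and not identically zero, so the case $\tilde\mu_E=\tilde\mu^-$ cannot occur along any subsequence of any admissible sequence. This proves (3).
\end{proof}

\section{Convergence of normals and uniqueness of tangent cones}\label{sec:normals}

In this section, $F_j$ is an admissible sequence with limit $E$. Our goal is the following pointwise statement.

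\begin{prop}\label{prop:pointwise}
Let $p_j\in\Sigma_j$ converge to $p$.
\begin{enumerate}
\item If $e(p_j)\to k\in S^1$, then $(p,k)\in\Lambda_E$.
\item If $E$ is an epigraph as in Proposition~\ref{prop:entire}, then $\liminf N_3(p_j)\ge0$.
\end{enumerate}
\end{prop}

Let $f=e_1=\Psi_y$. By \eqref{eq:conj}, the level curves of $f$ are nearly flow lines of $W_2$. We first show that a definite oscillation of $f$ along a single path forces a definite amount of energy.

\begin{lemma}\label{lem:levels}
Let $B'\Subset B$ be balls and let $-1<a<b<1$. Let $\Gamma_j\subset\Sigma_j\cap B'$ be smooth paths of bounded Euclidean length, with $f\le a$ at one endpoint and $f\ge b$ at the other. Let $G_j=\Sigma_j\cap B\cap\{a<f<b,\ |\alpha|\ge\theta\}$. Then
$$\liminf_{j\to\infty}\int_{G_j}\frac{|W_2|^2}{\alpha^2}>0.$$
If $\alpha<0$ on $\Gamma_j$, the same holds with $G_j\cap\{\alpha<0\}$ in place of $G_j$.
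\end{lemma}
\begin{proof}
We claim that for all $c\in(a,b)$ outside a set of measure $o(1)$, the level set $\{f=c\}$ contains an arc from $\Gamma_j$ to $\partial B$ on which $|\alpha|\ge\theta$. We consider only regular values of $f$ and of $f|_{\Gamma_j}$. Unless otherwise stated, lengths are measured in $g_\epsilon$. By the coarea formula and \eqref{eq:errors}, for $\varphi\ge0$,
\begin{equation}\label{eq:coarea}
\int_\R\int_{\{f=c\}}\varphi\ud s\ud c=\frac1\epsilon\int\varphi|\nabla f|\le\int\varphi\,(|W_2|+C\lambda/\epsilon).
\end{equation}

Take $\varphi=1+\theta^{-1}|\nabla\alpha|$ on $B\cap\{|\alpha|\le2\theta\}$, and $\varphi=0$ elsewhere. By \eqref{eq:admissible}, the integral of $|W|^2+|\nabla\alpha|^2$ over this set is at most $C\theta^2$. So the right side of \eqref{eq:coarea} is at most $C\theta$. After discarding a set of levels of measure $C\theta^{1/2}$, every component of $B\cap\{f=c\}$ is of one of two types. Either $|\alpha|\ge\theta$ along it, or $|\alpha|\le2\theta$ along it and its length is at most $\theta^{1/2}$. Components of the second type that meet $B'$ are closed curves.

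Call a remaining level \emph{bad} if all components that meet $\Gamma_j$ are closed curves, and call these components \emph{loops}. To prove the claim, we show that the bad levels have measure $o(1)$.

On a loop of the first type, $\alpha^{-2}W_2=\nabla(J_y/\alpha)$. On a loop of the second type, $|J_y|=|\alpha y-e_2|$ is bounded away from zero, because $e_2^2=1-c^2-\epsilon^2\alpha^2$. There $J_y^{-2}W_2=-\nabla(\alpha/J_y)$. In both cases, $\oint\rho\,W_2\cdot\dot\gamma=0$ for a weight $\rho$ with $C^{-1}\le\rho w^2\le C\theta^{-2}$. If we orient the loop by $\star\nabla f$ and parametrize it by length, \eqref{eq:conj} gives $\epsilon W_2\cdot\dot\gamma\ge|\nabla f|-\lambda$. Therefore
$$\oint|\nabla f|w^{-2}\ud s\le C\lambda\theta^{-2}\oint w^{-2}\ud s.$$
Let $I$ be a set of bad levels and let $O$ be the union of their loops. Let $L(c)$ be the total length of the loops at level $c$. Integrating over $I$ and using Cauchy--Schwarz, we get $\int_O|\nabla f|^2w^{-2}\le C\lambda^2\theta^{-4}\mu(O)$. Now use Cauchy--Schwarz again, with \eqref{eq:crude} and the bounds $\lambda\le\epsilon^{1.95}$ and $\theta^{-2}\le\epsilon^{-1/200}$:
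\begin{equation}\label{eq:loops}
\int_IL(c)\ud c=\frac1\epsilon\int_O|\nabla f|\le C\epsilon^{0.9}\mu(O)^{1/2}.
\end{equation}

We apply \eqref{eq:loops} twice. First, $\mu(O)\le C$, so after discarding levels of measure $C\epsilon^{0.4}$, we have $L(c)\le\epsilon^{1/2}$. The path $\Gamma_j$ can be cut into $C/\epsilon$ pieces of Euclidean diameter at most $\epsilon$. Hence the remaining loops lie in $C/\epsilon$ Kor\'anyi balls of radius $C\epsilon^{1/2}$, and (R1) gives $\mu(O)\le C\epsilon^{1/2}$. Applying \eqref{eq:loops} again and discarding levels of measure $C\epsilon^{0.05}$, we get $L(c)\le\epsilon^{1.1}$.

By (R2), each loop now bounds a disc in $\Sigma_j$ on which $|f-c|\le C\epsilon^{0.1}$. Unless $c$ is within $C\epsilon^{0.1}$ of $a$ or $b$, these discs contain neither endpoint of $\Gamma_j$. Then $\Gamma_j$ crosses each loop an even number of times. This is impossible, because $\Gamma_j$ crosses $\{f=c\}$ an odd number of times. The claim follows.

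Let $\eta\in C_c^\infty(B)$ equal $1$ on $B'$. Along each arc in the claim, $J_\eta/\alpha=\eta-e(\eta)/\alpha$ goes from $1$ to $0$. Its gradient is $W_\eta/\alpha^2$. By \eqref{eq:coarea} and \eqref{eq:admissible},
$$b-a-o(1)\le\int_{G_j}\frac{|W_\eta|}{\alpha^2}\,(|W_2|+C\lambda/\epsilon)\le C\Big(\int_{G_j}\frac{|W_2|^2}{\alpha^2}\Big)^{1/2}+o(1).$$
If $\alpha<0$ on $\Gamma_j$, then $\alpha<0$ on all of the arcs, which gives the last statement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Let $\zeta$ be a Lipschitz function on $\Sigma_j$ with $0\le\zeta\le1$, supported in $\{|\alpha|\ge\kappa\}$ and in a fixed ball. We have $W_i/\alpha^2=\nabla(x_i-e_i/\alpha)$. Integrating by parts and using \eqref{eq:errors} gives
\begin{equation}\label{eq:parts}
\int\zeta\frac{|W_i|^2}{\alpha^2}=\int\zeta\,W_i\cdot\nabla x_i+\int\frac{e_i}{\alpha}W_i\cdot\nabla\zeta+o(1).
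\end{equation}
In both parts, we use \eqref{eq:parts} to contradict Lemma~\ref{lem:levels}, passing to subsequences as needed.

(1) After a rotation, $k=(1,0)$. Suppose that $(p,k)\notin\Lambda_E$. Then there are a ball $B''$ centered at $p$ and a number $a_0\in(0,1)$ such that $A_j=\Sigma_j\cap B''\cap\{f\ge a_0\}$ has $\mu(A_j)\to0$. By \eqref{eq:energy}, the Euclidean area of $A_j$ also tends to zero. Fix balls $B'\Subset B\Subset B''$ centered at $p$, and numbers $a_0<a_1<a_2<a_3<1$.

We first find a path in $B'$ of bounded Euclidean length along which $f$ crosses $(a_1,a_2)$ or $(a_2,a_3)$. Follow the flow of $e$ from $p_j$ for a short fixed time. If $f$ falls to $a_2$, we are done. Otherwise, $x$ increases by a definite amount along the flow line. By the coarea formula, the flow line then meets a plane $\{x=c\}$ whose intersection with $A_j$ has Euclidean length $o(1)$. On $A_j$ we have $N_2=f>0$, so $\Sigma_j$ is transverse to $Y$. Thus the intersection consists of smooth curves along which $z-xy/2$ is strictly monotone. In particular, none of them is closed. The curve that meets the flow line is short, so it must reach $\{f=a_1\}$ inside $B'$. This gives the path.

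Let $G\colon\R\to[0,1]$ be smooth, with $G=0$ below $a_0$ and $G=1$ above $a_1$. Let $\eta\in C_c^\infty(B'';[0,1])$ equal $1$ on $B$. Apply \eqref{eq:parts} with $i=2$ and $\zeta=\eta\,G(f)(\chi^++\chi^-)$. By \eqref{eq:admissible} and \eqref{eq:errors}, the last integral in \eqref{eq:parts} is at most
$$C\big(\mu(A_j)^{1/2}+\|\nabla\chi^+\|_{L^2(B'')}+\|\nabla\chi^-\|_{L^2(B'')}+\lambda\big)=o(1).$$
In the first integral on the right, we can drop the factor $\chi^++\chi^-$ at a cost of $O(\theta)$. Let $\mathcal G$ be the primitive of $G$ that vanishes below $a_0$. By \eqref{eq:conj} and Stokes' theorem,
$$\Big|\int\eta\,G(f)W_2\cdot\nabla y\Big|=\Big|\int_{\Sigma_j}\eta\,\mathrm d\mathcal G(f)\wedge\mathrm dy\Big|=\Big|\int_{\Sigma_j}\mathcal G(f)\,\mathrm d\eta\wedge\mathrm dy\Big|.$$
The right side is at most $C$ times the Euclidean area of $A_j$. So $\int\zeta|W_2|^2/\alpha^2\to0$, which contradicts Lemma~\ref{lem:levels}.

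(2) Suppose that $N_3(p_j)\le-\sigma<0$. By (R2), the surfaces $\delta_{1/\epsilon}(p_j^{-1}\Sigma_j)$ subconverge in $C^1$ near the origin to a connected surface on which $N_3<0$. The function $e$ is not constant on this surface. Otherwise, the surface would be tangent to a left-invariant plane field transverse to $Z$, and such a plane field is a contact structure. So after a rotation, there are paths in $\Sigma_j\cap\{\alpha<0\}$, starting at $p_j$ and of length at most $C\epsilon$, along which $f$ crosses a fixed interval.

Let $\eta$ be a cutoff equal to $1$ on a ball $B$ centered at $p$, and let $\zeta=\eta\chi^-$. Sum \eqref{eq:parts} over $i$ and use \eqref{eq:sums}:
$$\int\zeta\frac{|W|^2}{\alpha^2}=-\int\alpha\,e\cdot\nabla\zeta+\sum_i\int\frac{e_i}{\alpha}W_i\cdot\nabla\zeta+o(1).$$
By Proposition~\ref{prop:entire}(3) and \eqref{eq:energy}, $\int w\chi^-\to0$ on balls. Together with \eqref{eq:admissible} and \eqref{eq:chi}, this shows that the right side tends to zero. Again this contradicts Lemma~\ref{lem:levels}.
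\end{proof}

\begin{cor}\label{cor:kuratowski}
If $E_j\to E$ is an expanding sequence, then $\Lambda_{E_j}\to\Lambda_E$ locally in the Hausdorff sense.
\end{cor}
\begin{proof}
By (F2), each point of $\Lambda_E$ is a limit of points of $\Lambda_{E_j}$. Conversely, suppose that $(q_j,k_j)\in\Lambda_{E_j}$ converge to $(p,k)$ along a subsequence. If the $\epsilon_j$ are small enough, there are $p_j\in\Sigma_j$ such that $(p_j,e(p_j))$ is within $1/j$ of $(q_j,k_j)$. Proposition~\ref{prop:pointwise}(1) gives $(p,k)\in\Lambda_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Translate $p$ to the origin and let $K=K(0)$. Let $E_\infty$ be a limit of $\delta_{1/r_j}E$, where $r_j\to0$. Since $\Lambda_E$ is closed, Corollary~\ref{cor:kuratowski} gives
\begin{equation}\label{eq:sandwich}
\{0\}\times K\subset\Lambda_{E_\infty}\subset\HH\times K.
\end{equation}
If $K=\{k\}$, then $E_\infty$ is the stated half-space by (F3).

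Otherwise, Proposition~\ref{prop:entire} applies. After passing to complements, $E_\infty=\{z>u\}$ with $u(0)=0$. By \eqref{eq:sandwich}, the convex function $d$ is a supremum of affine functions with gradients in $K$, and every $k\in K$ is a subgradient at $0$. Up to a constant, $d$ is therefore the support function
$$d_K(\bx)=\max_{k\in K}k\cdot\bx.$$
Since $\Lambda_{E_\infty}$ is forward invariant, $\partial E_\infty$ contains the rays from the origin with directions in $K$.

Let $(a,b)$ be a component of $S^1\setminus K$, with midpoint $m$. On the open sector between $a$ and $m$, we have $Dd_K=a$. So over this sector, $e_{E_\infty}=a$, and $\partial E_\infty$ is a union of horizontal rays in direction $a$. Since $\nabla_\HH(z-u)=\bx^\perp/2-Du$, this vector is a nonnegative multiple of $a^\perp$ almost everywhere on the sector. The same holds for $b$ on the sector between $m$ and $b$.

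The numbers $a^\perp\cdot m$ and $b^\perp\cdot m$ have opposite signs. Approaching the ray in direction $m$ from its two sides, we find that $u$ is both nonincreasing and nondecreasing along it. So $u=0$ on this ray. Hence $\partial E_\infty=\Sigma_K$ and $E_\infty=C_K$.

Thus there are at most two possible blow-ups of $E$, namely $C_K$ and the complement of $C_{-K}$. The curve $r\mapsto\delta_{1/r}E$ is continuous and precompact in $L^1_{\mathrm{loc}}$ as $r\to0$, so its set of limit points is connected. It is therefore a single point. The boundaries converge by (F2).
\end{proof}

\section{The structure of singularities}\label{sec:structure}

Convergence to $C_K$ does not by itself rule out thin folds in $\partial E$ near the singular point. The next proposition does.

\begin{prop}\label{prop:positive}
Let $E$ minimize perimeter near $0$, and suppose that $\delta_{1/r}E\to C_K$ as $r\to0$. Then $\alpha_E\ge c>0$ $\mu_E$--almost everywhere on a neighborhood of $0$.
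\end{prop}

The proof uses test functions that depend on $\Psi_\phi$. By \eqref{eq:errors}, these are almost constant along $W_\phi$, so they let us localize near one ray of $\Sigma_K$ at negligible cost. We first bound $\alpha$ below by a small negative number, then use a barrier to make it positive.

\begin{proof}
Let $E_j=\delta_{1/r_j}E$ be an expanding sequence, and let $\Sigma_{j,\epsilon}$ be the boundary of $F_{j,\epsilon}$. Set $\beta=1/100$ and $M=21+6/\beta$. Fix a ball $B$ that contains the Euclidean $1$--neighborhood of the part of $\Sigma_K$ over $\{|\bx|\le\sqrt{2M}+2\}$. Let
$$\mathcal K=\{(p,k):p\in\Sigma_K,\ k\in K,\ k\cdot\pi(p)=d_K(\pi(p))\}.$$
This closed set contains $\Lambda_{C_K}$. For every $\sigma>0$, if $j$ is large and $\epsilon\le\bar\epsilon_j$, then
\begin{equation}\label{eq:close}
\dist\big((p,e(p)),\mathcal K\big)<\sigma\qquad\text{for all $p\in\Sigma_{j,\epsilon}\cap B$ with $\alpha(p)\le1$}.
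\end{equation}
Indeed, along an admissible sequence of counterexamples, Proposition~\ref{prop:pointwise}(2) gives $N_3\to0$. Then $|e|\to1$, and Proposition~\ref{prop:pointwise}(1) gives a contradiction.

\emph{Step 1: Localizing near a ray.}
Fix $k_0\in K$, and let
$$\phi=\tfrac12|\bx+k_0|^2,\qquad s=e\cdot(\bx+k_0),\qquad\Psi=\Psi_\phi=e^\perp\cdot(\bx+k_0).$$
We regard $s$ and $\Psi$ also as functions of $(p,e)\in\mathcal K$. At a point of $\mathcal K$ with $e=k_0$ and $\Psi=0$, we have $\bx=tk_0$ and $d_K(tk_0)=t$. Since $K\ne\{k_0\}$, this forces $t\ge0$, so $s\ge1$. By compactness, $s>1/2$ at the points of $\mathcal K$ over $\overline B$ where $e$ is close to $k_0$ and $|\Psi|$ is small.

Choose a short open arc $I\ni k_0$ whose endpoints are not endpoints of components of $S^1\setminus K$. If $(p,k)\in\mathcal K$ and $k\in\partial I$, then $K$ accumulates at $k$ from both sides. So $\pi(p)$ is parallel to $k$, and $|\Psi|=|k^\perp\cdot k_0|>0$. Hence there is a $\tau\in(0,1)$ such that $k\in I$ and $s>1/2$ at all points of $\mathcal K\cap(\overline B\times\overline I)$ with $|\Psi|\le\tau$.

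Take $\sigma$ small in \eqref{eq:close}. On $\Sigma_{j,\epsilon}\cap B\cap\{\alpha\le1,\ |\Psi|\le\tau\}$, we then have $|e|\ge1/2$ and $e/|e|\notin\partial I$. The part $\Sigma'$ of this set where $e/|e|\in I$ is relatively open and closed, and $s\ge1/2$ on $\Sigma'$. Moreover, $\Sigma'\cap\{\phi\le M\}\Subset B$. Since $2\phi|e|^2=s^2+\Psi^2$, we have $\phi\le20$ on $\Sigma'\cap\{s\le3\}$.

Let $\Theta=G(\Psi)$, where $G\in C_c^\infty((-\tau,\tau);[0,1])$ and $G(0)=1$. From now on, $j$ is fixed, $\epsilon\to0$, and all integrals are over $\Sigma'$. The test functions below extend by zero to compactly supported Lipschitz functions on $\Sigma_{j,\epsilon}$.

\emph{Step 2: A lower bound for $\alpha$.}
On $\Sigma'\cap\{\alpha<0\}$, let
$$\zeta=J_\phi/\alpha=\phi+s/|\alpha|,\qquad v_0=(M-\zeta)_+,$$
and let $v_0=0$ where $\alpha\ge0$. Since $s\ge1/2$, we have $\alpha\le-1/(2M)$ and $\phi\le M$ on the support of $v_0$. Recall that $W_\phi=\alpha^2\nabla\zeta$. By \eqref{eq:errors} and \eqref{eq:crude},
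$$\int\Theta\alpha^2|\nabla v_0|^2=\int v_0\,(W_\phi\cdot\nabla\Theta+\Theta\div W_\phi)\le C\lambda\int(|W_\phi|+w)\to0.$$
By \eqref{eq:dive}, it follows that
$$\int\Theta|\alpha|v_0^2=\int e\cdot\nabla(\Theta v_0^2)\le C\int\big(\Theta|\nabla v_0|+|\nabla\Psi|\big)\to0.$$
If $s\le3$ and $\alpha\le-\beta/2$, then $\zeta\le20+6/\beta$, so $v_0\ge1$. Therefore
\begin{equation}\label{eq:step2}
\int_{\{s\le3,\ \alpha\le-\beta/2\}}\Theta\,(1+|\nabla\zeta|^2)\to0.
\end{equation}

\emph{Step 3: A barrier.}
On $\{|\alpha|\le1\}$, the fields $W_i$ and $W_\phi$ are bounded in $L^2$ by \eqref{eq:energy}. By \eqref{eq:errors}, $\nabla e$, $\nabla\Theta$, and $\nabla s-e$ tend to zero in $L^2$ there. By \eqref{eq:sums}, the field
$$\mathbf W=\nabla\alpha+\alpha^2e=\sum_ie_iW_i$$
is bounded in $L^2$ there, and $\div\mathbf W\to0$ in $L^1$.

Let $\omega(\alpha)$ be a cutoff that is $0$ for $\alpha\le-\beta$ and $1$ for $\alpha\ge-\beta/2$. Let
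$$b(s)=\beta\big((s-3)^2-2\big),\qquad v=(b(s)-\alpha)_+,\qquad\Xi=\Theta\,\omega(\alpha)\one_{\{s<3\}}.$$
Since $b\le-\beta$ on $[2,3]$, the function $\Xi v$ vanishes for $s\ge2$, so the last factor in $\Xi$ causes no discontinuity. On the support of $\Xi v$,
$$|\alpha|\le5\beta,\qquad|b'|\le5\beta,\qquad v\le6\beta,\qquad b''=2\beta.$$
Where $\omega'\ne0$, differentiating $\zeta=\phi-s/\alpha$ gives $|\nabla\alpha|\le C(1+|\nabla\zeta|+|\nabla e|)$. So by \eqref{eq:step2}, $\nabla\Xi\to0$ in $L^2(\{s<3,\ v>0\})$.

On this set, where $\Xi\neq 0$, we have $\nabla v=b'e-\nabla\alpha+o(1)$ in $L^2$. Also $\div(b'(s)e)=b''+\alpha b'+o(1)$. Test the divergence of $b'e-\mathbf W=\nabla v-\alpha^2e+o(1)$ against $\Xi v$:
$$\int\Xi\big(|\nabla v|^2+v(b''+\alpha b')\big)=\int\Xi\,\alpha^2e\cdot\nabla v+o(1).$$
By \eqref{eq:dive}, the integral on the right equals
$$-\int\Xi v\,(\alpha^3+2\alpha\,e\cdot\nabla\alpha)+o(1)=-\int\Xi v\,(\alpha^3+2\alpha b'-2\alpha\,e\cdot\nabla v)+o(1).$$
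Since $|\nabla v|^2-2\alpha v\,e\cdot\nabla v\ge-\alpha^2v^2$, we obtain
$$\int\Xi v\,(b''+3\alpha b'+\alpha^3-\alpha^2v)\le o(1).$$
The expression in parentheses is at least $2\beta-75\beta^2-275\beta^3\ge\beta$, so $\int\Xi v\to0$. We have $b\ge\beta$ for $s\le6/5$. Combining this with \eqref{eq:step2} gives
\begin{equation}\label{eq:step3}
\int_{\{s\le6/5,\ \alpha\le\beta/2\}}\Theta\to0.
\end{equation}

\emph{Step 4: Conclusion.}
The conditions $e/|e|\in I$, $G(\Psi)>1/2$, and $s<6/5$ define a neighborhood of $(0,k_0)$ in $\HH\times\R^2$ that does not depend on $j$ or $\epsilon$. Finitely many such neighborhoods cover $\{0\}\times K$. They also cover $B_\rho\times\{e:\dist(e,K)<\sigma\}$ if $\rho$ and $\sigma$ are small. Choose $\sigma$, and then $j$, so that Steps 1--3 apply to each of the corresponding $k_0$. By \eqref{eq:close} and \eqref{eq:step3},
$$\mu\big(\Sigma_{j,\epsilon}\cap B_\rho\cap\{\alpha\le\beta/2\}\big)\to0\qquad\text{as }\epsilon\to0.$$
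By \eqref{eq:energy}, $\alpha$ is uniformly integrable, so $\alpha_{E_j}\ge\beta/2$ on $B_\rho$. Scaling back proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Translate $p$ to the origin. Left translations are affine maps preserving the vertical direction, so this does not affect the statement. By Proposition~\ref{prop:positive},
$$|\partial_x\one_E|+|\partial_y\one_E|\le C\,\partial_z\one_E$$
near $0$. Thus $\one_E$ is monotone along an open Euclidean cone of directions. So in a small cylinder $U$ over a disc $D$ centered at $0$, we have $E=\{z>u\}$ with $u$ Lipschitz.

On $D$, we have $\pi_*\mu_E=|\bx^\perp/2-Du|\mathcal L^2$ and $\pi_*(\alpha_E\mu_E)=\mathcal L^2$. Hence $\bx^\perp/2-Du\ne0$ almost everywhere, and its direction is $e_E^\perp$. Varying $u$ shows that $e_E^\perp$ is divergence-free on $D$. So $e_E=Dd$ for a $1$--Lipschitz function $d$ with $d(0)=0$. By dominated convergence, $d$ calibrates $E$ in $U$. Since $\alpha_E\ge0$, equation \eqref{eq:transport} lets us apply Lemma~\ref{lem:rays} to $\tilde\mu_E$.

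Let $\rho$ be small, and let $A=\{|\bx|\le5\rho,\ d(\bx)\ge\rho\}$. Let $q\in\partial E\cap U$ with $|\pi(q)|<\rho/2$. Since $d$ is $1$--Lipschitz, $\dist(\pi(q),A)\ge\rho-d(\pi(q))>0$. If $k\in K(q)$, then by Lemma~\ref{lem:rays}, the horizontal segment from $q$ in direction $k$ with length $\rho-d(\pi(q))$ lies in $\partial E$ and ends over $A$. So it projects to a shortest segment.

Conversely, let $k$ be the direction of a shortest segment from $\pi(q)$ to $A$. The interior points of this segment have a unique nearest point in $A$. So $K(q')=\{k\}$ for the points $q'\in\partial E$ near $q$ that lie over them. Since $\Lambda_E$ is closed, $k\in K(q)$. This proves \eqref{eq:directions}.

For the second part, let $d=-\dist(\cdot,A)$. Suppose that the given point is at distance $10\rho$ from $A$, and let $D$ be the disc of radius $\rho$ around it. On $D$, the function $d+|\bx|^2/(18\rho)$ is convex. For $0\le s\le3\rho$, define $\Phi_s(\bx)=\bx+sDd(\bx)$ at the points of $D$ where $d$ is differentiable. Then
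$$|\Phi_s(\bx)-\Phi_s(\bx')|\ge\tfrac23|\bx-\bx'|,\qquad Dd\circ\Phi_s=Dd,\qquad\Phi_{3\rho}(\bx)\notin D.$$
So the measure $\int_0^{3\rho}(\Phi_s)_*(\mathcal L^2|_D)\ud s$ has a bounded density $m\ge0$, and the planar divergence of $m\,Dd$ is $1$ on $D$. Hence
$$\bx^\perp/2-m\,(Dd)^\perp=Du$$
for a Lipschitz function $u$ on $D$.

The set $E=\{z>u\}$ has $\nu_E=(Dd)^\perp$ and $\pi_*\mu_E=m\mathcal L^2$. Applying the divergence theorem to the fields $(Dd_\sigma)^\perp$ and letting $\sigma\to0$ shows that $E$ minimizes perimeter in $D\times\R$. By Proposition~\ref{prop:approx}, $Z\one_E\ll\mu_E$, so $m>0$ almost everywhere and $\Lambda_E$ has a nonempty fiber over each point of the graph. A limit of shortest segments is a shortest segment, so every $k\in K(q)$ is the direction of one. The argument of the previous paragraph now gives \eqref{eq:directions}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
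Part (1) follows from Theorem~\ref{thm:cone} and (F2), since the perimeter measure of a cone vanishes on $\partial B_1$.

For (2), cover the singular set by countably many neighborhoods as in Theorem~\ref{thm:structure}. In each one, the singular set projects into the set where the locally semiconcave function $\dist(\cdot,A)$ is not differentiable. That set is covered by countably many Lipschitz curves \cite{Alb94}. At a singular point $q$, the boundary of the tangent cone meets the $z$--axis only at the origin. By Theorem~\ref{thm:cone}, there is a $C(q)$ such that
$$|z(q^{-1}q')|\le C(q)|\pi(q)-\pi(q')|^2$$
for all $q'\in\partial E$ near $q$. So the singular set splits into countably many pieces on which $\pi$ is bi-Lipschitz for the Carnot--Carath\'eodory metric. This proves (2).

Finally, $\Lambda_E$ is closed, so its fibers vary upper semicontinuously. This gives the continuous extension in (3), and it shows that $\nu_E\cdot\nu_E(p)\ge1/2$ almost everywhere near a flat point $p$. Monti and Vittone \cite{MV12} proved that if the horizontal normal of a set has a positive lower bound against a fixed vector in a ball, then the boundary of the set is an intrinsic Lipschitz graph there. This proves (3).
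\end{proof}

\end{document}
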